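\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\setlist{nosep}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Fitt}{\operatorname{F}}
\newcommand{\Sol}{\operatorname{R}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ftwo}{\mathbf F_2}
\newcommand{\normal}{\mathrel{\triangleleft}}

\title{A Uniform Isaacs--Navarro--Wolf Theorem\\ and Character Tables with Few Zeros in Each Row}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

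\maketitle

\begin{abstract}
We prove that every finite solvable group has at most $29$ irreducible characters whose product is zero everywhere outside the Fitting subgroup. We deduce that the character degrees of an arbitrary finite group are bounded in terms of the largest number of zeros in a row of its character table. This contains a conjecture of Moret\'o and Sangroniz. We also show that Miller's conjecture on the zeros and roots of unity among the values of an irreducible character holds for solvable groups and fails in general.
\end{abstract}

\section{Introduction}

Let $G$ be a finite group, with Fitting subgroup $\Fitt(G)$ and solvable radical $\Sol(G)$. Isaacs, Navarro, and Wolf \cite{INW} conjectured that if $G$ is solvable, then each $x\in G\setminus\Fitt(G)$ is a zero of some irreducible character. Proofs were given recently by Yan and Zhang \cite{YZ} and by Rossi \cite{Rossi}. In these results the character depends on $x$. We show that a fixed number of characters accounts for all $x$ at once.

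\begin{theorem}
\label{thm:main}
Every finite group $G$ has at most $29$ irreducible characters whose product vanishes on $\Sol(G)\setminus\Fitt(G)$. In particular, if $G$ is solvable, this product vanishes on $G\setminus\Fitt(G)$.
\end{theorem}

The conjecture of \cite{INW} concerns one column of the character table at a time, while Theorem~\ref{thm:main} forces many zeros into a single row. Let $m(G)$ be the largest number of conjugacy classes on which an irreducible character of $G$ vanishes. Burnside's theorem on zeros says that if $m(G)=0$, then all irreducible characters are linear. We extend it to every value of $m(G)$.

\begin{theorem}
\label{thm:rows}
There is a function $f$ such that every finite group $G$ has an abelian normal subgroup of index at most $f(m(G))$. In particular, $\chi(1)\le f(m(G))$ for all $\chi\in\Irr(G)$.
\end{theorem}

The groups with $m(G)=1$ were determined by Chillag \cite{Chillag}, and those with $m(G)=2$ were studied by Bianchi, Chillag, and Gillio \cite{BCG}. Qian \cite{Qian} bounded the Fitting height of a solvable group in terms of $m(G)$. Moret\'o and Sangroniz \cite{MS} improved his bound, bounded the order of a nonabelian nilpotent group, and conjectured that both $|G:\Fitt(G)|$ and the derived length of a solvable group $G$ are bounded in terms of $m(G)$. Theorem~\ref{thm:rows} gives both assertions. The order of $G$ cannot be bounded, since $m(G)=1$ for the dihedral group of order $2p$ with $p$ an odd prime.

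Our third result counts elements in place of classes. For $\chi\in\Irr(G)$, let $\vartheta(\chi)$ be the proportion of $g\in G$ for which $\chi(g)$ is zero or a root of unity. Thompson proved that $\vartheta(\chi)>1/3$; see \cite[Problem~3.15]{Isaacs}. Miller \cite{Miller} conjectured that $\vartheta(\chi)\ge1/2$, and verified this for nilpotent groups and for several families of simple groups.

\begin{theorem}
\label{thm:miller}
If $G$ is solvable, then $\vartheta(\chi)\ge1/2$ for all $\chi\in\Irr(G)$. On the other hand, a group of the form $C_5^{11}\rtimes\SL_2(11)$ has an irreducible character $\chi$ with $\vartheta(\chi)\le13/30$.
\end{theorem}

The bound $1/2$ is attained in the dihedral group of order $10$. We do not determine the best constant for arbitrary groups, and we do not treat the companion conjecture for columns in \cite{Miller}. The number $29$ is unlikely to be optimal. The group $S_4$ needs two characters, and we do not know whether two always suffice.

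The proof of Theorem~\ref{thm:main} goes as follows. An orbit theorem of Moret\'o and Wolf \cite{MW}, sharpened by Yang \cite{Yang}, leaves seven factors of the Fitting series, and we find four characters for each. As all elements must be treated together, we cannot reduce to one involution on an irreducible module, as is done in \cite{YZ}. Instead, two characters dispose of the elements that move a primitive component of the module (Section~2). On each component some vector has a stabilizer of order at most $2$ (Section~3); this replaces the classification of Wolf used in \cite{YZ}. In Section~4 we borrow the central idea of Yan and Zhang, which combines a sum of commutator forms with Rado's theorem, and apply it to the radical of the form. This gives the other two characters. Theorems~\ref{thm:rows} and~\ref{thm:miller} are proved in Sections~5 and~6. The classification of finite simple groups enters only in Lemma~\ref{lem:radical}.

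Groups are finite, apart from ambient matrix groups, and our notation for complex characters follows \cite{Isaacs}. We write $\Fitt_i(G)$ for the terms of the ascending Fitting series, with $\Fitt_0(G)=1$. Modules are finite. A completely reducible module is a direct sum of irreducible modules over prime fields, possibly of different characteristics.

\section{The reduction to primitive components}

\begin{proposition}
\label{prop:reduction}
Theorem~\ref{thm:linear} below implies Theorem~\ref{thm:main}.
\end{proposition}

\begin{theorem}
\label{thm:linear}
Let $V$ be a completely reducible module for a group $H$, and let $F$ be a nilpotent normal subgroup of $H$ acting faithfully on $V$. Then there are normal subgroups $K_2\le K_1\le F$ of $H$, vectors $v_1,v_2,v_3\in V$, and $\psi\in\Irr(H)$ such that
\begin{enumerate}[label=(\roman*)]
\item $C_F(v_1)\le K_1$;
\item $C_{K_1}(v_2)\le K_2$;
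\item $\psi(x)=0$ whenever $1\ne x\in C_{K_2}(v_3)$.
\end{enumerate}
\end{theorem}

We also need the orbit theorem mentioned above. The earlier version in \cite{MW} has $\Fitt_9$ in place of $\Fitt_7$, and would give $37$ in place of $29$.

\begin{theorem}[Yang \cite{Yang}]
\label{thm:yang}
If $V$ is a faithful completely reducible module for a solvable group $H$, then $C_H(v)\le\Fitt_7(H)$ for some $v\in V$.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Let $A\normal G$ and $\lambda\in\Irr(A)$. Every $\chi\in\Irr(G\mid\lambda)$ is induced from the stabilizer of $\lambda$. Hence
\begin{equation}
\label{eq:clifford}
 \chi(x)\ne0\quad\Longrightarrow\quad
 \text{some $G$-conjugate of $x$ fixes $\lambda$}.
\end{equation}

We first find four irreducible characters whose product vanishes on $\Fitt_2(G)\setminus\Fitt(G)$. Put
\[
 H=G/\Fitt(G),\qquad F=\Fitt_2(G)/\Fitt(G),\qquad V=\Irr(\Fitt(G)/\Phi(G)).
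\]
By Gasch\"utz's theorem \cite[III.4.2 and III.4.5]{Huppert}, $\Fitt(G)/\Phi(G)$ is the Fitting subgroup of $G/\Phi(G)$ and is a direct product of abelian minimal normal subgroups. Thus $V$ is a completely reducible $H$-module. Moreover, $\Fitt(G)/\Phi(G)$ is the Fitting subgroup of the solvable group $\Fitt_2(G)/\Phi(G)$, and so contains its centralizer in that group. Therefore $F$ is faithful on $V$.

Apply Theorem~\ref{thm:linear}, and choose $\chi_j\in\Irr(G\mid v_j)$ for $j=1,2,3$. Let $x\in\Fitt_2(G)\setminus\Fitt(G)$ have image $h\in F$, and suppose that no $\chi_j$ vanishes at $x$. By \eqref{eq:clifford}, each $v_j$ is fixed by a conjugate of $h$. Since $K_1$ and $K_2$ are normal, (i) gives $h\in K_1$, and then (ii) gives $h\in K_2$. Now (iii) gives $\psi(h)=0$. So $\chi_1,\chi_2,\chi_3$ and the inflation of $\psi$ are as required.

Doing this for $G/\Fitt_i(G)$ with $0\le i\le6$, we obtain at most $28$ irreducible characters whose product vanishes on $\Fitt_8(G)\setminus\Fitt(G)$. Finally, let $R=\Sol(G)$, so that $\Fitt_i(R)=\Fitt_i(G)$ for all $i$. Theorem~\ref{thm:yang}, applied to the action of $R/\Fitt(R)$ on $\Irr(\Fitt(R)/\Phi(R))$, gives $\lambda\in\Irr(\Fitt(G))$ whose stabilizer in $R$ lies in $\Fitt_8(G)$. By \eqref{eq:clifford}, any member of $\Irr(G\mid\lambda)$ vanishes on $R\setminus\Fitt_8(G)$.
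\end{proof}

The vector $v_1$ comes from a known fact about nilpotent permutation groups, which we prove for convenience.

\begin{lemma}
\label{lem:colors}
Let $N$ be a nilpotent permutation group on a finite set $\Sigma$. Then some coloring $\Sigma\to\{0,1,2\}$ has trivial stabilizer in $N$.
\end{lemma}

\begin{proof}
The orbits can be colored separately, so assume that $N$ is transitive. We show by induction on $|\Sigma|$ that $N$ has at least three regular orbits on the colorings. This is clear if $|\Sigma|=1$. Otherwise a point stabilizer lies in a normal subgroup $M$ of prime index $r$, and $N/M$ permutes the $M$-orbits $\Sigma_1,\ldots,\Sigma_r$ regularly. By induction, the group induced by $M$ on $\Sigma_1$ has three regular orbits $a,b,c$ on the colorings of $\Sigma_1$. Translating by $N$, we may speak of colorings of type $a$, $b$, or $c$ on each $\Sigma_i$.

Give $\Sigma_1$ a coloring of type $a$, and the other $\Sigma_i$ colorings of type $b$. An element preserving the result fixes $\Sigma_1$, so it lies in $M$, and then it acts trivially on each $\Sigma_i$. The pairs $(b,c)$ and $(c,a)$ give two further regular orbits. The three orbits are distinct because they involve different sets of types.
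\end{proof}

Until the end of Section~4, let $H$, $F$, and $V$ be as in Theorem~\ref{thm:linear}. Write $V$ as a direct sum of irreducible modules. In each summand choose a system of imprimitivity with as many components as possible, allowing a single component. This gives
\[
 V=\bigoplus_{W\in\Omega}W,
\]
where $H$ permutes $\Omega$, and the group $J_W\le\GL(W)$ induced by $N_H(W)$ is irreducible and primitive.

In each $H$-orbit on $\Omega$ of size greater than $1$, choose a block that is minimal subject to having more than one element. It may be the whole orbit. Let $\Sigma$ be the set of all $H$-translates of the chosen blocks. Then the stabilizer in $H$ of each $\Delta\in\Sigma$ acts primitively on $\Delta$, and the members of $\Omega$ lying in no such $\Delta$ are fixed by $H$. Let $K_1$ be the kernel of the action of $F$ on $\Sigma$, and let $K_2$ be the kernel of its action on $\Omega$. Both are normal in $H$.

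\begin{lemma}
\label{lem:two-vectors}
There are $v_1,v_2\in V$ with $C_F(v_1)\le K_1$ and $C_{K_1}(v_2)\le K_2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:colors}, some coloring $c:\Sigma\to\{0,1,2\}$ has stabilizer $K_1$ in $F$. Since $|\Delta|\ge2$ for $\Delta\in\Sigma$, we can choose $v_1$ with exactly $c(\Delta)$ nonzero components in each $\Delta$. An element fixing $v_1$ preserves $c$, which proves the first assertion.

Choose $v_2$ with exactly one nonzero component in each $\Delta$. The group induced by $K_1$ on $\Delta$ is a nilpotent normal subgroup of a primitive permutation group. If it is nontrivial, then its center is transitive, and so it is regular. An element of $C_{K_1}(v_2)$ fixes one member of each $\Delta$. It therefore fixes all of them, and lies in $K_2$.
\end{proof}

\section{The primitive components and their commutator forms}

In this section $W$ is a finite vector space over $\mathbf F_p$, the group $J\le\GL(W)$ is irreducible and primitive, and $N$ is a nilpotent normal subgroup of $J$. We do not assume that $J$ is solvable.

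Since $O_p(J)=1$, the order of $N$ is prime to $p$. Every abelian normal subgroup of $J$ acts homogeneously, so it spans a field in $\End(W)$ and is cyclic. By a theorem of P.~Hall \cite[III.13.10]{Huppert}, each Sylow subgroup of $N$ is therefore a central product of two groups. The first is trivial or extraspecial. The second is cyclic, or is a dihedral, semidihedral, or generalized quaternion $2$-group of order at least $16$. Put $C=C_N(N')$ and $Z=Z(C)$. It follows that $Z$ is cyclic, that the Sylow subgroups of $N/Z$ are elementary abelian, and that
\[
 N'\le Z,\qquad |N:C|\le2,\qquad |C:Z|=e^2
\]
for some integer $e$.

Let $K$ be the field spanned by $Z$, and put $q=|K|$ and $n=\dim_KW$. The group $C$ acts $K$-linearly, and its absolutely irreducible constituents have degree $e$. Hence $e$ divides $n$. If $N\ne C$, then $q=q_0^2$ with $q_0$ odd, and the elements of $N\setminus C$ are semilinear for the automorphism of $K$ of order $2$.

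The next lemma is a fixed point count of the kind used throughout \cite{ManzWolf}.

\begin{lemma}
\label{lem:small-stabilizer}
There is $w\in W$ with $|C_N(w)|\le2$.
\end{lemma}

\begin{proof}
The group $N/Z$ permutes the $K$-lines of $W$. For $w\ne0$ we have $C_Z(w)=1$, so $C_N(w)$ embeds in the stabilizer of $Kw$ in $N/Z$. It suffices to find a line whose stabilizer has order at most $2$. Any line will do if $e=1$, so assume that $e\ge2$. Then $q\ge3$. Let $\epsilon(x)$ be the proportion of lines fixed by $x\in N$. The average order of a line stabilizer is
\[
 \mu=\sum_{xZ\in N/Z}\epsilon(x).
\]
Since $3$ divides $|N:Z|$ only if it divides $e$, it is enough to prove that
\begin{equation}
\label{eq:average}
 \mu<4,\qquad\text{and}\qquad \mu<3\ \text{ if }\ 3\mid e.
\end{equation}

Let $x\in C\setminus Z$ have order $s$ modulo $Z$. The homomorphism $y\mapsto[x,y]$ from $C$ to $Z$ has an image of order $s$. So $x$ is conjugate to $\zeta x$ for every $s$th root of unity $\zeta$. As $x^s$ is scalar, $x$ has either no eigenvalue in $K$ or exactly $s$ eigenspaces, each of d\!imension $n/s$. The function $s(|W|^{1/s}-1)$ decreases with $s$, and thus
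\begin{equation}
\label{eq:linear-ratio}
 \epsilon(x)\le\frac{s(|W|^{1/s}-1)}{|W|-1}
 \le\frac2{|W|^{1/2}+1}\le\frac2{q^{e/2}+1}.
\end{equation}

Suppose that $N=C$. Then
\[
 \mu\le1+\frac{2(e^2-1)}{q^{e/2}+1}.
\]
If $3\mid e$, then $3\mid q-1$, so $q\ge4$ and $\mu\le25/9$. In general the right side is at most $4$, with equality only for $(e,q)=(4,3)$. In that case $N/Z$ has exponent $2$, and $\mu=4$ would force every $x\in N$ to have an eigenvalue $\pm1$. The scalar $x^2$ would then be $1$ for all $x$, and $N$ would be abelian. This is false, so \eqref{eq:average} holds.

Now suppose that $N\ne C$, and let $x\in N\setminus C$. To bound $\epsilon(x)$ from above we may replace $x$ by its $2$-part, so that $x^2\in Z$. If $x$ fixes a line, then some scalar multiple $x'$ of $x$ fixes a nonzero vector. The square of $x'$ is scalar, and hence is $1$. By Hilbert's Theorem~90, the fixed vectors of $x'$ form a space of dimension $n$ over $\mathbf F_{q_0}$, and every line fixed by $x'$ is spanned by one of them. Consequently
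\[
 \epsilon(x)\le\frac{q_0^n-1}{q_0-1}\cdot\frac{q_0^2-1}{q_0^{2n}-1}
 =\frac{q_0+1}{q_0^n+1}\le\frac4{3^e+1}.
\]
There are $e^2$ cosets of $Z$ outside $C$. Using \eqref{eq:linear-ratio} with $q\ge9$, we get
\[
 \mu\le1+\frac{6e^2-2}{3^e+1}.
\]
This bound is $16/5$ for $e=2$ and at most $20/7$ for $e\ge3$, so \eqref{eq:average} holds again.
\end{proof}

A \emph{symplectic space} will mean an $\Ftwo$-space with a nondegenerate alternating bilinear form. When $N$ has no regular orbit, the stabilizers of order $2$ give rise to such a space.

\begin{lemma}
\label{lem:form}
Suppose that $C_N(w)=\langle t\rangle$ has order $2$ for some $0\ne w\in W$. Let $\mathcal T=t^J$ and $X=\langle\mathcal T\rangle\le N$. Then the following hold.
\begin{enumerate}[label=(\roman*)]
\item Each member of $\mathcal T$ generates the stabilizer in $N$ of some vector.
\item There is a unique homomorphism $\beta:X'\to\{\pm1\}$ with kernel $[X',X]$.
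\item There are a symplectic space $(E,B)$ and a surjective homomorphism $\pi:X\to E$ such that $\beta([x,y])=(-1)^{B(\pi(x),\pi(y))}$ for all $x,y\in X$.
\item The set $\pi(\mathcal T)$ spans $E$ and does not contain $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $N\normal J$. The normal $2$-subgroup $X$ of $J$ is nonabelian, since otherwise it would span a field and $t$ could not fix $w$. The group $X'\le Z$ is cyclic, and $X/X'$ is elementary abelian because $X$ is generated by involutions. So $X'/[X',X]$ is a nontrivial cyclic group of exponent $2$, which gives (ii).

The group $\bar X=X/[X',X]$ has a derived subgroup of order $2$. Hence $E=\bar X/Z(\bar X)$ is elementary abelian, and taking commutators defines a nondegenerate alternating form $B$ on $E$. This gives (iii), with $\pi$ the natural map. Clearly $\pi(\mathcal T)$ spans the nonzero space $E$. As $\pi(\mathcal T)$ is a single $J$-orbit, it does not contain $0$.
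\end{proof}

\section{The third vector and the character}

We use the following case of Rado's theorem \cite{Rado}. A proof is also given in \cite[Section~4]{YZ}.

\begin{lemma}
\label{lem:rado}
Let $A_1,\ldots,A_k$ be finite subsets of a vector space. Suppose that, for each $I\subseteq\{1,\ldots,k\}$, the span of $\bigcup_{i\in I}A_i$ has dimension at least $|I|$. Then one can choose linearly independent vectors $a_i\in A_i$, for $1\le i\le k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
We return to the notation of Section~2. By Lemma~\ref{lem:two-vectors}, it remains to find $v_3$ and $\psi$.

For $W\in\Omega$, the image $N_W$ of $K_2$ in $\GL(W)$ is a nilpotent normal subgroup of $J_W$. Write $x_W\in N_W$ for the image of $x\in K_2$. Let $\Omega_0$ be the $H$-invariant set of those $W$ on which $N_W$ has no regular orbit. For $W\notin\Omega_0$, put $X_W=1$ and choose $u_W\in W$ with $C_{N_W}(u_W)=1$.

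If $W\in\Omega_0$, then $N_W$ is nonabelian, so the vector supplied by Lemma~\ref{lem:small-stabilizer} is nonzero and has a stabilizer of order $2$. Lemma~\ref{lem:form} then provides $\mathcal T_W$, $X_W$, $\beta_W$, $(E_W,B_W)$, and $\pi_W$. We choose $\mathcal T_W$ for one $W$ in each $H$-orbit and transport it by $H$ to the other members of the orbit. This is well defined since $\mathcal T_W$ is $J_W$-invariant. Thus
\[
 P=\{x\in K_2: x_W\in X_W\text{ for all }W\in\Omega\}
\]
is a normal subgroup of $H$.

Let $(\mathcal E,B)$ be the orthogonal direct sum of the spaces $(E_W,B_W)$ for $W\in\Omega_0$. Define homomorphisms
\[
 \pi:P\to\mathcal E,\quad x\mapsto(\pi_W(x_W))_{W\in\Omega_0},
 \qquad
 \beta:P'\to\{\pm1\},\quad y\mapsto\prod_{W\in\Omega_0}\beta_W(y_W).
\]
By the uniqueness in Lemma~\ref{lem:form}(ii), conjugation by $H$ only permutes the factors in the last product. So $\beta$ is $H$-invariant. Also
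\[
 \beta([x,y])=(-1)^{B(\pi(x),\pi(y))}\qquad(x,y\in P).
\]
Let $\mathcal R$ be the radical of the restriction of $B$ to $\pi(P)$.

Choose any $\psi\in\Irr(H\mid\beta)$. Since $\beta$ is invariant, a representation affording $\psi$ sends each $z\in P'$ to the scalar $\beta(z)$. If $x\in P$ and $\pi(x)\notin\mathcal R$, then $\beta([x,y])=-1$ for some $y\in P$, and
\[
 \psi(x)=\psi(x^y)=\psi(x[x,y])=-\psi(x).
\]
We have shown that
\begin{equation}
\label{eq:off-radical}
 \psi(x)=0\qquad\text{for all $x\in P$ with }\pi(x)\notin\mathcal R.
\end{equation}

For $I\subseteq\Omega_0$, let $\mathcal E_I=\bigoplus_{W\in I}E_W$. The form $B$ is nondegenerate on $\mathcal E_I$ and zero on $\mathcal R\cap\mathcal E_I$, so
\[
 \dim\bigl((\mathcal E_I+\mathcal R)/\mathcal R\bigr)
 =\dim\mathcal E_I-\dim(\mathcal R\cap\mathcal E_I)
 \ge\tfrac12\dim\mathcal E_I\ge|I|.
\]
As $\pi_W(\mathcal T_W)$ spans $E_W$, Lemma~\ref{lem:rado} gives elements $t_W\in\mathcal T_W$, for $W\in\Omega_0$, such that the vectors $\pi_W(t_W)$ are linearly independent modulo $\mathcal R$. Choose $u_W\in W$ with $C_{N_W}(u_W)=\langle t_W\rangle$, and put $v_3=\sum_{W\in\Omega}u_W$.

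Let $1\ne x\in C_{K_2}(v_3)$. Then $x_W=1$ for $W\notin\Omega_0$, and $x_W\in\{1,t_W\}$ for $W\in\Omega_0$. In particular $x\in P$. Since $F$ is faithful, $\pi(x)$ is the sum of a nonempty set of the vectors $\pi_W(t_W)$. Hence $\pi(x)\notin\mathcal R$, and $\psi(x)=0$ by \eqref{eq:off-radical}.
\end{proof}

In view of Proposition~\ref{prop:reduction}, this also proves Theorem~\ref{thm:main}.

\section{Groups with few zeros in each row}

Fix $m\ge1$ and a group $G$ with $m(G)\le m$. In this section \emph{bounded} means bounded by a function of $m$ alone. Inflation shows that $m(G/N)\le m$ for all $N\normal G$.

We use Landau's observation \cite{Landau} that, for each $k$, the equation $1/n_1+\cdots+1/n_k=1$ has only finitely many solutions in positive integers. In particular, the order of a group is bounded in terms of its number of classes.

\begin{lemma}
\label{lem:radical}
The index $|G:\Sol(G)|$ is bounded. If $G$ is not solvable, then some irreducible character of $G/\Sol(G)$ vanishes at an element of prime order.
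\end{lemma}

\begin{proof}
We may assume that $\Sol(G)=1\ne G$. The socle of $G$ is a product $M=S_1\times\cdots\times S_n$ of nonabelian simple groups, and $G$ embeds in $\Aut(M)$.

Call a prime divisor $p$ of the order of a simple group $S$ \emph{admissible} if $S$ has an irreducible character of $p$-defect zero. For nonabelian $S$, every prime divisor $p\ge5$ is admissible, and so is every prime divisor when $S$ is of Lie type \cite{GO}. Choose an admissible prime $p_i$ for each $S_i$, using the same prime for isomorphic factors. Let $\theta_i\in\Irr(S_i)$ have $p_i$-defect zero, and let $\chi\in\Irr(G)$ lie over $\theta_1\times\cdots\times\theta_n$. In each constituent of $\chi_M$ the $i$th factor has $p_i$-defect zero. By \cite[Theorem~8.17]{Isaacs}, $\chi$ vanishes at $(x_1,\ldots,x_n)\in M$ whenever $p_i$ divides the order of $x_i$ for some $i$.

This proves the second assertion. The number of nonidentity coordinates is constant on $G$-classes, so it also gives $n\le m$. Let $S=S_i$. Elements of $S$ that are conjugate in $G$ are conjugate under $\Aut(S)$. Hence, for each admissible $p$, the elements of $S$ of order divisible by $p$ form at most $m$ orbits under $\Aut(S)$.

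If $S$ is alternating of degree $d\ge7$, then counting cycle types of elements of order $5$ gives $\lfloor d/5\rfloor\le m$. If $S$ is of Lie type, then the number $k^*(S)$ of orbits of $\Aut(S)$ on $S$ is at most $1+m\log_2|S|$. On the other hand, Pyber \cite[Section~4]{Pyber} proved that
\[
 \log k^*(S)\ge c\,(\log|S|/\log\log|S|)^{1/2}
\]
for an absolute constant $c>0$; see also \cite[Section~2]{BMT}. So $|S|$ is bounded in every case, and hence so is $|G|$.
\end{proof}

\begin{lemma}
\label{lem:fitting-index}
The set $\Sol(G)\setminus\Fitt(G)$ is a union of at most $29m$ classes of $G$, and $|G:\Fitt(G)|$ is bounded.
\end{lemma}

\begin{proof}
The first statement is immediate from Theorem~\ref{thm:main}. It follows that $\Sol(G)/\Fitt(G)$ has at most $1+29m|G:\Sol(G)|$ classes. Now apply Lemma~\ref{lem:radical} and Landau's theorem.
\end{proof}

For the next step we need two results on automorphisms with few fixed points. Let $r$ be a prime, and let $\alpha$ be an automorphism of a nilpotent group $Q$ with at most $c$ fixed points.
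\begin{enumerate}[label=(\alph*)]
\item If $\alpha$ has order $r$, then $Q$ has a subgroup whose index is bounded in terms of $r$ and $c$ and whose class is bounded in terms of $r$ (Khukhro \cite{Khukhro}).
\item If $Q$ is an $r$-group and $\alpha$ has order $r^a$, then the derived length of $Q$ is bounded in terms of $r^a$ and $c$ (Shalev \cite{Shalev}).
\end{enumerate}

\begin{lemma}
\label{lem:derived-length}
The group $G$ has a nilpotent normal subgroup of bounded index and bounded derived length.
\end{lemma}

\begin{proof}
We may assume that $G$ is nonabelian. We first find a nilpotent $N\normal G$ of bounded index, and a coset $xN$ of prime order $r$ in $G/N$, such that $xN$ meets at most $29m$ classes of $G$.

If $\Fitt(G)<\Sol(G)$, take $N=\Fitt(G)$ and $x\in\Sol(G)$, and use Lemma~\ref{lem:fitting-index}. If $\Fitt(G)=\Sol(G)<G$, take $N=\Fitt(G)$, and let $xN$ be a zero provided by Lemma~\ref{lem:radical}. If $G$ is nilpotent, then a nonlinear irreducible character is induced from a normal subgroup $N$ of prime index $r$. It vanishes outside $N$, so $r\le m+1$ and any $x\notin N$ will do.

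Replacing $x$ by its $r$-part does not change $xN$, so we assume that $x$ is an $r$-element. The coset $xN$ is a union of at most $29m|G:N|$ orbits under conjugation by $N$. If $x=y_1,\ldots,y_k$ represent these orbits, then counting elements gives
\[
 \sum_{i=1}^k\frac1{|C_N(y_i)|}=1.
\]
Hence $|C_N(x)|$ is bounded. Since $r\le|G:N|$ and $x^r\in C_N(x)$, the order of $x$ is bounded too. By (b), $O_r(N)$ has bounded derived length.

As $x^r\in O_r(N)$, the automorphism induced by $x$ on $O_{r'}(N)$ has order $1$ or $r$. In the first case $O_{r'}(N)\le C_N(x)$, and in the second case (a) applies. Either way $O_{r'}(N)$ has bounded derived length.
\end{proof}

\begin{lemma}
\label{lem:metabelian}
If $G$ has a metabelian normal subgroup $M$ of index $t$, then $\chi(1)\le2mt^2$ for all $\chi\in\Irr(G)$.
\end{lemma}

\begin{proof}
Let $\theta$ be an irreducible constituent of $\chi_M$. Choose $L$ maximal such that $M'\le L\le M$ and $\theta_L$ has a linear constituent $\lambda$. If some $y\in M\setminus L$ fixed $\lambda$, then every irreducible character of $L\langle y\rangle$ over $\lambda$ would be linear, contrary to the choice of $L$. So $\theta=\lambda^M$, and $\theta$ vanishes outside the normal subgroup $L$ of $M$, which has index $\theta(1)$.

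Suppose that $\theta(1)\ge2t$. There are at most $t$ conjugates of $L$ in $G$, and together they contain at most half of the cosets of $M'$ in $M$. By Clifford's theorem, $\chi$ vanishes on all the remaining cosets. There are at least $\theta(1)/2$ of these, and a class of $G$ meets at most $t$ of them. Thus $\theta(1)\le2mt$. The same inequality is trivial when $\theta(1)<2t$, and the lemma follows from $\chi(1)\le t\theta(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rows}]
By Lemma~\ref{lem:derived-length}, it is enough to prove the following. If $m(G)\le m$ and $G$ has a solvable normal subgroup $N$ of index $t$ and derived length $d$, then $G$ has an abelian normal subgroup whose index is bounded in terms of $m$, $t$, and $d$.

We use induction on $d$, the case $d\le1$ being trivial. Let $A$ be the last nontrivial term of the derived series of $N$. By induction, $G/A$ has an abelian normal subgroup $M/A$ whose index is bounded in terms of $m$, $t$, and $d$. Since $M$ is metabelian, Lemma~\ref{lem:metabelian} bounds the largest irreducible character degree $b$ of $G$ in the same terms. By a theorem of Isaacs and Passman \cite[Theorem~12.23]{Isaacs}, $G$ has an abelian subgroup of index at most $(b!)^2$. Its normal core is the required subgroup.
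\end{proof}

\section{Zeros and roots of unity}

The solvable case of Theorem~\ref{thm:miller} rests on the following consequence of the standard theory of fully ramified sections. For more precise results on $\varphi\bar\varphi$, see Ferguson and Isaacs \cite{FI}.

\begin{lemma}
\label{lem:primitive-values}
If $\varphi$ is a primitive irreducible character of a solvable group $G$, then $|\varphi(g)|^2$ is a rational integer for every $g\in G$.
\end{lemma}

\begin{proof}
We use induction on $\varphi(1)$. We may assume that $\varphi(1)>1$, and that $G\le\GL(U)$ for a complex space $U$ affording $\varphi$. Let $Z=Z(G)$, and let $E/Z$ be a chief factor of $G$. By primitivity, $Z(E)=Z$ and $U$ is homogeneous as an $E$-module. Thus $U=U_1\otimes U_2$, where $E$ acts irreducibly on $U_1$ and trivially on $U_2$, and $\dim U_1=|E:Z|^{1/2}>1$.

Each $g\in G$ is a root of unity times $g_1\otimes g_2$, with $g_i\in\SL(U_i)$ of finite order. The elements $g_2$ generate a finite solvable group. It is irreducible and primitive on $U_2$, since an invariant subspace or a system of imprimitivity in $U_2$ would give one in $U$. By induction, $|\tr g_2|^2$ is an integer.

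The number $|\tr g_1|^2$ is the trace of conjugation by $g_1$ on $\End(U_1)$. A transversal for $Z$ in $E$ is a basis of this space. So the trace is the sum of the scalars $[y,g]$ over $yZ\in C_{E/Z}(g)$. As $yZ\mapsto[y,g]$ is a linear character of $C_{E/Z}(g)$, this sum is $0$ or $|C_{E/Z}(g)|$. Hence $|\varphi(g)|^2=|\tr g_1|^2|\tr g_2|^2$ is an integer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:miller}]
Let $G$ be solvable, and write $\chi=\varphi^G$ with $\varphi$ a primitive irreducible character of a subgroup. By Lemma~\ref{lem:primitive-values}, the values of $\nu=(\varphi\bar\varphi)^G$ are nonnegative integers. Their average is $[\varphi,\varphi]=1$, so $\nu(g)\le1$ for at least half of the elements $g\in G$. For such $g$, the induction formula for $\chi(g)$ has at most one nonzero term, and that term has modulus $1$. A cyclotomic integer of modulus $1$ is a root of unity. Therefore $\vartheta(\chi)\ge1/2$.

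For the example, let $S=\SL_2(11)$ act on the $11$ cosets of a subgroup $T\cong\SL_2(5)$. Let $A\cong C_5^{11}$ be the permutation module over $\mathbf F_5$, and put $G=A\rtimes S$. Choose $\lambda\in\Irr(A)$ that is nontrivial on the coordinate fixed by $T$ and trivial on the other ten. Its stabilizer in $G$ is $AT$, and we extend $\lambda$ trivially over $T$. If $\varphi\in\Irr(T)$ has degree $2$, then $\chi=(\lambda\varphi)^G$ is irreducible of degree $22$. For $a\in A$ and $s\in S$ we have
\[
 \chi(as)=\sum_i\zeta_i\,\varphi(s_i),
\]
where $i$ runs over the points fixed by $s$, each $\zeta_i$ is a fifth root of unity, and each $s_i\in T$ is conjugate to $s$ in $S$.

Let $\bar s$ be the image of $s$ in $\PSL_2(11)$, a group of order $660$. This group has $264$ elements of order $5$, each fixing one point, and $110$ elements of order $3$, each fixing two points. If $\bar s$ has order $5$, then $|\chi(as)|=(\sqrt5\pm1)/2$. If $\bar s$ has order $3$, then the two values $\varphi(s_i)$ are both $-1$ or both $1$, according as $s$ has order $3$ or $6$. So $\chi(as)=\pm(\zeta_1+\zeta_2)$, which has modulus $2$ or $(\sqrt5\pm1)/2$. None of these values is zero or a root of unity. Hence
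\[
 \vartheta(\chi)\le1-\frac{264+110}{660}=\frac{13}{30}.\qedhere
\]
\end{proof}

\end{document}
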